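\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\oR}{\overline{R}}
\newcommand{\uR}{\underline{R}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\DIV}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Porous medium equation with fractional pressure and growth:\\ Invasion of the whole space and position of the front}
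\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A population which grows logistically and moves down the gradient of the fractional pressure $(-\Delta)^{-s}u$ has a free boundary but obeys no comparison principle, so that the classical theory of Fisher-KPP fronts does not apply. We determine how fast it spreads, in every dimension and for every weak solution with finite entropy dissipation. The front is at distance of order $t$ for $s<1/2$, at distance $(1+o(1))\frac1\pi t\log t$ for $s=1/2$, and at distance $(1+o(1))C_{d,s}t^{1/(2-2s)}$, with an explicit constant, for $s>1/2$. In the last two cases the invaded region is asymptotically a ball. Behind the front the density converges uniformly to~$1$. The same proof gives the leading-order position of the front for the Fisher-KPP equation with a fat-tailed nonlocal advection. We read the entropy as an invaded volume and its dissipation as a nonlocal perimeter, and we combine the sharp isoperimetric inequality with De Giorgi iterations performed at the scale of the front.
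\end{abstract}

\section{Introduction}

The speed of a biological invasion depends on the way individuals disperse. With linear or porous medium diffusion, a logistically growing population spreads linearly in time. With long jumps, modeled by a fractional Laplacian, it spreads exponentially fast. A third mechanism is long range repulsion: individuals do not jump, but they are pushed by a pressure to which the whole population contributes. Its standard model is the porous medium equation with fractional pressure of Caffarelli and V\'azquez \cite{CV}, which in the presence of growth reads
\begin{equation}\label{model}
\partial_t u=\DIV\big(u\nabla(-\Delta)^{-s}u\big)+u(1-u)\quad\text{in }\R^d\times(0,\infty),\qquad 0<s<1.
\end{equation}
To our knowledge, the propagation law for \eqref{model} was not known for any $s$. The equation is degenerate and solutions cannot be compared, so that one can neither linearize at $u=0$ nor use subsolutions.

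We find this law by building on an idea of Elbar, Perthame, Poiatti and Skrzeczkowski \cite{EPPS}. For a nonlocal Cahn-Hilliard model on the torus, they observed that transport and growth dissipate the same entropy, which forces invasion, and they used De Giorgi iterations as a substitute for the maximum principle. On the torus there is no spreading rate to be found. We show that in $\R^d$ the same entropy determines this rate, and even gives the exact constant when the front accelerates.

\subsection{Mathematical setting}

Let $d\geq1$. We denote by $\Sp$ the unit sphere of $\R^d$ (with the counting measure if $d=1$), and we set $\Sp_+=\{\omega\in\Sp:\omega_1>0\}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. We study
\begin{equation}\label{eq}
\partial_t u+\DIV(uV)=\nu\Delta u+uG(u),\qquad V=K\ast u,\qquad u(0)=u_0,
\end{equation}
where the repulsive force $K$ is built from a radial kernel $J$ by
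\begin{equation}\label{defK}
K(z)=q(|z|)\frac{z}{|z|^{d}},\qquad q(r)=\frac1{|\Sp|}\int_{|y|>r}J(y)\diff y.
\end{equation}

\begin{Ass}[Kernel]\label{ass:J}
The function $J$ is positive, radial and nonincreasing in $|z|$, and $|z|^{d+\alpha}J(z)\to J_\infty\in(0,\infty)$ as $|z|\to\infty$, for some $\alpha\in(0,2)$. Moreover, one of the following holds:

(A) $\nu=0$ and $J(z)=J_\infty|z|^{-d-\alpha}$, with $J_\infty=\alpha2^{\alpha-1}\pi^{-d/2}\,\Gamma(\frac{d+\alpha}2)/\Gamma(1-\frac\alpha2)$;

(B) $\nu>0$ and $J\in L^1(\R^d)$.
\end{Ass}

In case (A), $J$ is the kernel of $(-\Delta)^{\alpha/2}$ and $\widehat V(\xi)=-i\xi|\xi|^{\alpha-2}\widehat u(\xi)$. This is the velocity in \eqref{model}, with $\alpha=2-2s$. Case (B) is the Fisher-KPP equation with nonlocal advection of \cite{HH}, a typical example being $d=1$ and $K(x)=\operatorname{sign}(x)(1+|x|)^{-\alpha}$.

\begin{Ass}[Growth and initial condition]\label{ass:G}
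The function $G$ is Lipschitz on $[0,1]$, $G(1)=0$ and $G(u)\geq c(1-u)$ for some $c>0$. The initial condition is compactly supported, $0\leq u_0\leq1$ and $u_0\not\equiv0$.
\end{Ass}

Both assumptions are in force throughout. Unless indicated otherwise, $c$ and $C$ are positive constants depending only on $d,J,\nu,G$. We have
\begin{equation}\label{Jbounds}
c(1+|z|)^{-d-\alpha}\leq J(z)\leq C|z|^{-d-\alpha},\qquad q(r)\leq Cr^{-\alpha},\qquad q(r)\sim\frac{J_\infty}{\alpha}r^{-\alpha}\ \text{ as }r\to\infty.
\end{equation}
The kernel defines the quadratic form $\E(f)=\E(f,f)$, where
\[
\E(f_1,f_2)=\frac12\iint J(x-y)\big(f_1(x)-f_1(y)\big)\big(f_2(x)-f_2(y)\big)\diff x\diff y.
\]
Let $\ell=1$ in case (A) and $\ell=0$ in case (B). The precise meaning of $V$ is
\begin{equation}\label{split}
V(x)=\bar V(x)+\int_{|z|\leq\ell}K(z)\big(u(x-z)-u(x)\big)\diff z,\qquad \bar V=\bar K\ast u,\quad \bar K=K\one_{|z|>\ell}.
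\end{equation}
If $0\leq u\leq1$, then $\|\bar V\|_{L^\infty}\leq C(1+\|u\|_{L^1})$. In case (A) we have $|K|=|z|J/\alpha$, so that $\|V-\bar V\|_{L^2}^2\leq C\E(u)$ by the Cauchy-Schwarz inequality. In both cases, for test functions $\phi$,
\begin{equation}\label{divV}
\langle\DIV V,\phi\rangle=\E(u,\phi).
\end{equation}
In case (B), this is the identity $\DIV K=\|J\|_{L^1}\delta_0-J$.

By a \emph{weak solution} we mean a function $u\in C_{weak}([0,\infty);L^2(\R^d))$ with $0\leq u\leq1$ and $u(0)=u_0$, which solves \eqref{eq} in the sense of distributions and satisfies
\[
\sup_{t\leq T}\|u(t)\|_{L^1}+\int_0^T\big(\E(u)+\nu\|\nabla u\|_{L^2}^2\big)\diff t<\infty\qquad\text{for all }T>0.
\]
Terms containing $\nu$ are omitted in case (A). Identities and inequalities involving $\ddt$ are understood after integration between two arbitrary times.

\begin{lemma}\label{exist}
There exists a weak solution of \eqref{eq}.
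\end{lemma}

The proof is in Appendix \ref{app}. Uniqueness is not needed, since our results hold for all weak solutions.

The entropy of \cite{EPPS} is the integral of $u\log u-u+1$, which is infinite in our setting. We use instead
\begin{equation}\label{defH}
H(t)=\int g(u(t))\diff x,\quad g(u)=u-u\log u,\qquad \D(t)=\E(u(t))+\int uG(u)\log\frac1u\diff x,
\end{equation}
which satisfy $\ddt H\geq\D$. Since $g$ increases from $g(0)=0$ to $g(1)=1$, the quantity $H$ measures the invaded volume. The dissipation $\D$ is a phase transition energy with wells at $0$ and $1$, and it measures the nonlocal perimeter of the invaded region.

\subsection{The main results}

When $\alpha\leq1$, we define
\begin{equation}\label{defR}
\begin{aligned}
R(t)&=(\alpha\kappa t)^{1/\alpha},&\kappa&=\frac{2^{1-\alpha}J_\infty}{\alpha(1-\alpha)}\int_{\Sp_+}\omega_1^{2-\alpha}\diff\omega&&\text{if }\alpha<1,\\
R(t)&=\kappa\,t\log t,&\kappa&=J_\infty\int_{\Sp_+}\omega_1\diff\omega&&\text{if }\alpha=1.
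\end{aligned}
\end{equation}
The first theorem places all the level sets of $u$, as well as its free boundary, at distance $(1+o(1))R(t)$ from the origin.

\begin{theorem}[Accelerated invasion]\label{thm:acc}
Let $0<\alpha\leq1$ and let $u$ be a weak solution of \eqref{eq}. For every $\eta\in(0,1)$, as $t\to\infty$,
\[
\|1-u(t)\|_{L^\infty(\{|x|\leq(1-\eta)R(t)\})}\to0,\qquad \|u(t)\|_{L^\infty(\{|x|\geq(1+\eta)R(t)\})}\to0.
\]
In case (A), the second norm is zero for all large $t$.
\end{theorem}

For Equation \eqref{model}, the formula $\int_{\Sp_+}\omega_1^p\diff\omega=\pi^{\frac{d-1}2}\Gamma(\frac{p+1}2)/\Gamma(\frac{d+p}2)$ gives
\[
R(t)=\frac{t\log t}{\pi}\quad\text{if }s=\frac12,\qquad
R(t)=\left(\frac{(1-s)\,\Gamma(s-\frac12)\,\Gamma(\frac d2+1-s)}{\sqrt\pi\,\Gamma(s)\,\Gamma(\frac d2+s)}\;t\right)^{\frac1{2-2s}}\quad\text{if }s>\frac12.
\]
The second theorem shows that $s=1/2$ is exactly the threshold for acceleration.

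\begin{theorem}[Linear invasion]\label{thm:lin}
Let $1<\alpha<2$. There exist $0<c_-\leq c_+$, depending only on $d,J,\nu,G$, such that every weak solution of \eqref{eq} satisfies, as $t\to\infty$,
\[
\|1-u(t)\|_{L^\infty(\{|x|\leq c_-t\})}\to0,\qquad \|u(t)\|_{L^\infty(\{|x|\geq c_+t\})}\to0.
\]
In case (A), the second norm is zero for all large $t$.
\end{theorem}

The exact constant in Theorem \ref{thm:acc} comes from two extremal properties of the ball. Among densities $0\leq u\leq1$ supported in a ball, the full ball pushes its boundary hardest. This bounds the outer radius from above. Among sets of given volume, the ball has the least nonlocal perimeter. This bounds the volume from below. By the divergence theorem, the two bounds lead to the same differential equation.

\begin{remark}
The function $R$ does not depend on $G$, $\nu$ or $u_0$. For $\alpha>1$ the speed should depend on the profile of the front, and we do not prove that one can take $c_-$ and $c_+$ arbitrarily close to each other.
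\end{remark}

\subsection{Literature review}

\textbf{Fisher-KPP fronts.} Spreading at a constant speed is classical for linear diffusion \cite{AW}, and it is known with great precision for porous medium diffusion \cite{DQZ}. Exponential spreading was proved by Cabr\'e and Roquejoffre \cite{CR} for the fractional Laplacian, and by Stan and V\'azquez \cite{StV} for the diffusion $(-\Delta)^su^m$. Recently, Berestycki and Mellet \cite{BM} found the speed in a nonlocal model of growth and congestion. These results rest on comparison principles.

\medskip
\noindent\textbf{Nonlocal advection.} The closest work is that of Hamel and Henderson \cite{HH}, who treat \eqref{eq} for $d=1$, $\nu=1$ and bounded odd kernels. For fat-tailed kernels which are monotone on each half-line, they prove acceleration through upper and lower bounds on the total mass, and the exponent $1/\alpha$ for $\alpha<1$ appears there. Their class of kernels is wider than (B). For kernels with a power tail, Theorem \ref{thm:acc} adds the exact constant, the position of the level sets, the convergence to $1$ and the critical law $t\log t$. It also covers all dimensions and the degenerate case. For short range repulsion, traveling waves are studied in \cite{GHT}, partly by entropy methods.

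\medskip
\noindent\textbf{Fractional pressure.} Without growth, existence and finite propagation for \eqref{model} are due to Caffarelli and V\'azquez \cite{CV}, who also noted that comparison fails; see \cite{BIK,Imbert} for extensions. De Giorgi iterations based on truncated entropies were introduced for this equation by Caffarelli, Soria and V\'azquez \cite{CSV} to prove H\"older regularity. Our Proposition \ref{prop:local} is a variant of their energy inequalities. For $s\leq1/2$ the front is faster than the natural scaling of their equation, and we need the growth term to close the iteration.

\medskip
\noindent\textbf{Entropy and phase transition energies.} The entropy structure comes from \cite{EPPS}. For local equations, lower bounds on speeds which combine a gradient term with a reaction term go back to \cite{BD,CKOR}. Energies of the form $\D$ are known to scale like $r^{d-\alpha}$, $r^{d-1}\log r$ or $r^{d-1}$, according to the sign of $\alpha-1$; see Alberti, Bouchitt\'e and Seppecher \cite{ABS} and Savin and Valdinoci \cite{SV1,SV2}. We give direct proofs of the inequalities of this type that we need.

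\section{Basic a priori estimates}

The velocity generated by a full ball of large radius $r$, and the time needed to cross it, are of order
\[
v(r)=\begin{cases}r^{1-\alpha}&\text{if }\alpha<1,\\ \log(e+r)&\text{if }\alpha=1,\\ 1&\text{if }\alpha>1,\end{cases}
\qquad\text{and}\qquad\tau(r)=\frac r{v(r)}.
\]
One checks directly that
\begin{equation}\label{tau}
r^\alpha\leq C\tau(r)\ \ (r\leq1),\qquad c\leq\tau(r)\leq r^\alpha\ \ (r\geq1),\qquad \frac{\tau(r)}{\tau(\rho)}\leq C\Big(\frac r\rho\Big)^{\alpha/2}\ \ (r\leq\rho).
\end{equation}
From now on, $u$ is a fixed weak solution.

\subsection{Control of the moments and of the outer radius}

\begin{lemma}\label{lem:mom}
The moment $\int u(t)e^{\langle x\rangle}\diff x$ is locally bounded in time and bounded away from zero. If $\phi$ is $C^1$ in $t$ and $C^2$ in $x$, and if $\phi$ and these derivatives are $O(e^{|x|})$ locally in time, then
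\begin{equation}\label{mom}
\begin{split}
\ddt\int u\phi&=\int u\big(\partial_t\phi+\bar V\cdot\nabla\phi+\nu\Delta\phi+G(u)\phi\big)+N(\phi),\\
N(\phi)&=\frac12\iint_{|x-y|\leq\ell}K(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big)u(x)u(y)\diff x\diff y.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported $\phi$, restrict the integral in \eqref{split} to $|z|>\eps$, use that $K$ is odd and let $\eps\to0$. This gives \eqref{mom}. Since $|z||K(z)|$ is locally integrable and $u\leq1$,
\begin{equation}\label{Nbound}
|N(\phi)|\leq C\int u(x)\sup_{B_1(x)}|D^2\phi|\diff x.
\end{equation}
Hence \eqref{mom} extends to functions $\phi$ which are bounded together with their derivatives. The choice $\phi=1$ shows that the mass is nondecreasing and grows at most exponentially. The functions $\phi_n=ne^{\langle x\rangle}/(n+e^{\langle x\rangle})$ satisfy $|\nabla\phi_n|+|D^2\phi_n|\leq C\phi_n$. The Gronwall lemma then bounds $\int u\phi_n$ locally in time, uniformly in $n$. The general case follows by truncation and dominated convergence.
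\end{proof}

\begin{proposition}[Outer radius]\label{prop:outer}
There is an increasing $C^1$ function $\oR\geq4$, tending to infinity, such that
\begin{equation}\label{outer}
\int u(t)e^{|x|-\oR(t)}\diff x\leq1,\qquad \|\bar V(t)\|_{L^\infty}+\oR'(t)\leq Cv(\oR(t))\qquad\text{for all }t\geq0,
\end{equation}
and $\oR(t)\sim R(t)$ if $\alpha\leq1$. In case (A), $u(x,t)=0$ for a.e. $|x|\geq\oR(t)+1$. In case (B), $u(x,t)^2\leq C\oR(t)^de^{\oR(t)-|x|}$ for $t\geq1$ and a.e. $x$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The velocity.} Set $m(t)=\log\int u(t)e^{\langle x\rangle}\diff x$ and $Q(r)=\int_1^{1+r}q$. Fix $t$ and $r\geq\max(m(t),4)$. The mass of $u$ outside $B_r$ is at most $1$. Therefore the points $y$ with $|y|\geq r$ or $|x-y|\leq1$ contribute at most a constant $C_0$ to $|\bar V(x)|$. For the other points we write $y=x-\sigma\omega$, so that $K(x-y)\diff y=q(\sigma)\,\omega\diff\sigma\diff\omega$. For each $\omega$, the variable $\sigma>1$ ranges over an interval no longer than the chord cut by $B_r$ on the line $x+\R\omega$. Since $q$ is nonincreasing, we get first
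\begin{equation}\label{Vall}
|\bar V(x)|\leq C_0+|\Sp|Q(2r)\leq Cv(r).
\end{equation}
Next let $|x|\geq r-\sqrt r$, and choose coordinates in which $x=|x|e_1$. The chord has length $2(r^2-|x|^2(1-\omega_1^2))_+^{1/2}\leq2r|\omega_1|+3r^{3/4}$. Discarding the directions with $\omega_1\leq0$, we obtain
\begin{equation}\label{Vrad}
\frac x{|x|}\cdot\bar V(x)\leq b(r):=C_0+\int_{\Sp_+}\omega_1\,Q(2r\omega_1+3r^{3/4})\diff\omega\qquad\text{for }|x|\geq r-\sqrt r.
\end{equation}
The function $b$ is continuous and nondecreasing, and $b\leq Cv$ on $[4,\infty)$. If $\alpha\leq1$, then $b\sim\kappa v$ by Lemma \ref{lem:asym}.

\medskip
\textbf{Step 2. The moment.} Let $\mu$ be the probability measure $ue^{\langle x\rangle-m}\diff x$. By \eqref{mom} and \eqref{Nbound},
\[
m'\leq C+\int\frac x{\langle x\rangle}\cdot\bar V\diff\mu.
\]
When $m\geq4$, the set $\{|x|<m-\sqrt m\}$ contributes at most $Cv(m)m^de^{-\sqrt m}\leq C$ to this integral, by \eqref{Vall}. With \eqref{Vrad}, we find that $\widetilde m=\max(m,4)$ satisfies $\widetilde m'\leq b(\widetilde m)+C_1$ a.e. We define $\oR$ by
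\[
\oR'=b(\oR)+C_*,
\]
where $C_*\geq C_1$ and $\oR(0)>\widetilde m(0)$ are adjusted in Step 3. As long as $\oR-\widetilde m$ is positive, it is nondecreasing. Hence
\begin{equation}\label{gap}
\oR(t)-\widetilde m(t)\geq\oR(0)-\widetilde m(0)>0\qquad\text{for all }t\geq0.
\end{equation}
This and \eqref{Vall} prove \eqref{outer}. For $\alpha\leq1$, Lemma \ref{lem:asym} gives $\oR\sim R$.

\medskip
\textbf{Step 3. The support in case (A).} Let $a=a(x,t)=|x|-\oR(t)$ and
\[
a_n=1-2^{-n},\qquad y_n=\sup_{t\geq0}\int_{\{a\geq a_n\}}u\,e^{a}\diff x.
\]
Fix $\theta\in(0,1)$ such that $|z||K(z)|\in L^{1/(1-\theta)}(B_1)$, and let $L=\max(2^{d+2},4^{1/\theta})$. We take $\oR(0)$ so large that $u_0$ is supported in $B_{\oR(0)}$ and, by \eqref{gap}, $y_0\leq1$ is as small as we wish. We prove by induction that $y_n\leq y_0L^{-n}$.

Assume this up to rank $n$. We use \eqref{mom} with $\phi=\psi(a)e^a$, where $\psi$ is smooth and nondecreasing, $\psi=0$ for $a\leq(a_n+a_{n+1})/2$ and $\psi=1$ for $a\geq a_{n+1}$. We can ensure that $|D^2\phi|\leq C4^ne^a$. In $N(\phi)$, the pairs with both points in $\{a<a_n\}$ do not contribute. The pairs with both points in $\{a\geq a_n\}$ contribute at most $C4^ny_n^{1+\theta}$, by the H\"older inequality and $u\leq1$. The mixed pairs give $\int u\,W\cdot\nabla\phi$, where
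\[
W(x)=\int_{|x-y|\leq1,\ a(y,t)<a_n}K(x-y)u(y)\diff y.
\]
The support of $\phi$ is at distance at least $1/4$ from $\{a<0\}$, and at least $2^{-j-3}$ from $\{a_j\leq a<a_{j+1}\}$ for $j<n$. On this support,
\[
|W|\leq C_2\Big(1+\sum_{j<n}2^{(d+1)j}y_j\Big)\leq3C_2,
\]
where $C_2$ depends only on $d$ and $\alpha$. We choose $C_*=\max(C_1,3C_2+\max G+1)$. Since $\partial_a\phi\geq\phi\geq0$, inequality \eqref{Vrad} with $r=\oR(t)$ yields $\partial_t\phi+(\bar V+W)\cdot\nabla\phi+G(u)\phi\leq-\phi$. Thus
\[
\ddt\int u\phi\leq-\int u\phi+C4^ny_n^{1+\theta},\qquad\int u_0\phi(\cdot,0)=0.
\]
It follows that $y_{n+1}\leq C4^ny_n^{1+\theta}\leq Cy_0^\theta\,y_0L^{-n}$, which closes the induction when $Cy_0^\theta\leq1/L$. Letting $n\to\infty$, we get $u=0$ on $\{a\geq1\}$.

\medskip
\textbf{Step 4. The tail in case (B).} Here $V=\bar V$ and we take $C_*=C_1$. For $t\geq1$ and $\lambda=1/\oR(t)$, the function $f(y,t')=u(x+\lambda y,t+\lambda^2t')$ solves in $B_1\times(-1,0)$ an equation whose drift $\lambda V$ is bounded by a constant, thanks to \eqref{outer}. Also $\iint f^2\leq\iint f\leq C\lambda^{-d}e^{\oR(t)-|x|}$ on this cylinder. We conclude with Lemma \ref{lem:moser} and the weak continuity in time.
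\end{proof}

The elementary inequality $g(u)\leq au+e^{-a}$, valid for all $a\in\R$, shows with $a=\langle x\rangle$ that $H$ is locally bounded. With $a=|x|-\oR(t)$, it gives
\begin{equation}\label{gtail}
\int_{|x|\geq\oR(t)}g(u(t))\diff x\leq C\oR(t)^{d-1}.
\end{equation}

\subsection{Global and local entropy estimates}

We first check that weak solutions satisfy the chain rule. The argument is the commutator estimate of Constantin, E and Titi \cite{CET}.

\begin{lemma}\label{lem:chain}
Let $\beta\in C^2([0,1])$ and $\Pi(u)=u\beta'(u)-\beta(u)$. For smooth $\phi$ with compact support in space,
\[
\ddt\int\beta(u)\phi+\E(u,\Pi(u)\phi)+\nu\int\beta''(u)|\nabla u|^2\phi=\int\beta(u)\big(\partial_t\phi+V\cdot\nabla\phi+\nu\Delta\phi\big)+\int\beta'(u)uG(u)\phi.
\]
\end{lemma}

\begin{proof}
In case (B), $V$ and $\DIV V$ are bounded, $u\in L^2(0,T;H^1)$ and $\partial_tu\in L^2(0,T;H^{-1})$. The usual chain rule and \eqref{divV} give the result.

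In case (A), denote by a subscript $\eps$ the convolution in space with a standard mollifier $\varphi_\eps$. Then $\partial_tu_\eps+\DIV(u_\eps V_\eps)=(uG(u))_\eps-\DIV r_\eps$, with
\[
r_\eps(x)=\int\varphi_\eps(z)\big(u(x-z)-u_\eps(x)\big)\big(V(x-z)-V(x)\big)\diff z.
\]
We multiply by $\beta'(u_\eps)\phi$ and use \eqref{divV}. This gives the identity for $u_\eps$ and $V_\eps$, with source $(uG(u))_\eps$, up to an error bounded by $C(\beta,\phi,T)\|r_\eps\|(1+\|\nabla u_\eps\|)$. The norms are those of $L^2(\R^d\times(0,T))$. By $0\leq u\leq1$ and the Plancherel theorem,
\begin{align*}
\|r_\eps\|^2&\leq C\eps^{2-\alpha}\int_0^T\!\!\int\min\big(|\eps\xi|^\alpha,|\eps\xi|^{\alpha-2}\big)\,|\xi|^\alpha|\widehat u|^2\diff\xi\diff t,\\
\|\nabla u_\eps\|^2&\leq C\eps^{\alpha-2}\int_0^T\!\!\int|\xi|^\alpha|\widehat u|^2\diff\xi\diff t.
\end{align*}
The second integral is finite, and the first one tends to zero by dominated convergence. So the error vanishes as $\eps\to0$. In $L^2(0,T;H^{\alpha/2})$ we have $u_\eps\to u$ strongly and $\Pi(u_\eps)\phi\rightharpoonup\Pi(u)\phi$ weakly, which handles the term in $\E$. The other terms converge because $u_\eps(t)\to u(t)$ in $L^2$ for every $t$, and $V_\eps\to V$ in $L^2_{loc}$.
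\end{proof}

For a level $k\in[\frac12,1]$ we introduce
\[
w_k=(k-u)^+,\qquad h_k=\Big(u\log\frac uk-u+k\Big)\one_{u<k},\qquad S_k=uG(u)\log\frac ku\,\one_{u<k}.
\]
Note that $\frac12w_k^2\leq h_k\leq w_k$ and $h_1=1-g(u)$.

\begin{proposition}[Entropy inequalities]\label{prop:local}
We have $\ddt H\geq\D$. Moreover, let $0\leq\zeta\leq1$ be smooth, with compact support in space, $|\nabla\zeta|\leq\Lambda$ and $|D^2\zeta|\leq\Lambda^2$. Then, for $k\in[\frac12,1]$,
\begin{equation}\label{local}
\begin{split}
\ddt\int h_k\zeta^2&+\frac12\E(\zeta w_k)+\int\zeta^2\big(\nu|\nabla w_k|^2+S_k\big)\\
&\leq\int h_k(\partial_t+\bar V\cdot\nabla)\zeta^2+C(\Lambda^\alpha+\Lambda^2)\,|\{\zeta w_k>0\}|.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Write $w=w_k$. We apply Lemma \ref{lem:chain} to functions $\beta_n$ such that $\beta_n(k)=\beta_n'(k)=0$ and $0\leq\beta_n''(u)\uparrow u^{-1}\one_{0<u<k}$. The functions $\Pi_n$ are $1$-Lipschitz and $\Pi_n(u)\to-w$. Thus $\Pi_n(u)\phi\rightharpoonup-w\phi$ weakly for the form $\int_0^T\E$. For $\phi\geq0$ we obtain
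\begin{equation}\label{master}
\ddt\int h_k\phi-\E(u,w\phi)+\int\phi\big(\nu|\nabla w|^2+S_k\big)\leq\int h_k\big(\partial_t\phi+V\cdot\nabla\phi+\nu\Delta\phi\big).
\end{equation}

\textit{The global inequality.} For $k=1$ and $\phi=\phi(x)$, by \eqref{divV}, this implies
\[
\ddt\int g(u)\phi\geq\E(u,u\phi)+\int S_1\phi+\int g(u)(V\cdot\nabla\phi+\nu\Delta\phi).
\]
We take a standard cutoff $\phi(x/n)$ and let $n\to\infty$. The last term vanishes since $g(u)\in L^1\cap L^\infty$ and $V\in L^\infty+L^2$. Also $\E(u-u\phi(\cdot/n))\to0$ in $L^1(0,T)$. Hence $\ddt H\geq\D$.

\textit{The local inequality.} Take $\phi=\zeta^2$, and set $Z=\{\zeta w>0\}$ and $\widetilde w=(u-k)^+$. Since $u=k-w+\widetilde w$ and $w\widetilde w=0$,
\[
-\E(u,w\zeta^2)=\E(\zeta w)+X-\frac12\iint J(x-y)w(x)w(y)|\zeta(x)-\zeta(y)|^2,
\]
where $X=\iint J(x-y)\zeta(x)^2w(x)\widetilde w(y)\geq0$. The last integrand vanishes unless $x\in Z$ or $y\in Z$. Its integral is therefore at most $2|Z|\int J(z)\min(1,\Lambda^2|z|^2)\diff z\leq C\Lambda^\alpha|Z|$. Next, $\nu\int h_k\Delta\zeta^2\leq C\Lambda^2|Z|$.

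It remains to treat $V-\bar V$ in case (A). For $x\in Z$,
\[
\zeta(x)|u(x)-u(y)|\leq|(\zeta w)(x)-(\zeta w)(y)|+\Lambda|x-y|+\zeta(x)\widetilde w(y).
\]
We use $h_k\leq w\leq1$, $\widetilde w\leq1$, $|K|=|z|J/\alpha$ and the Young inequality to get
\begin{align*}
\int h_k(V-\bar V)\cdot\nabla\zeta^2&\leq C\Lambda\int_Z\int_{|x-y|\leq1}|x-y|J(x-y)\,w(x)\zeta(x)|u(x)-u(y)|\diff y\diff x\\
&\leq\frac12\E(\zeta w)+X+C\Lambda^2|Z|\int_{|z|\leq1}|z|^2J(z)\diff z.
\end{align*}
Inserting these bounds in \eqref{master} proves \eqref{local}.
\end{proof}

\section{Accelerated invasion: proof of Theorem \ref{thm:acc}}

We first show that the invaded volume is asymptotically that of $B_{\oR(t)}$. The part of this ball where $u$ is not close to $1$ then has small relative measure, although it could still contain very large holes. We remove them by De Giorgi iterations on a region whose size is comparable to $R(t)$. The first two subsections are valid for all $\alpha\in(0,2)$.

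We call $E=\{u\geq\frac14\}$ the invaded set, and we write $\chi=\one_E$. We have $S_1\geq c\,u\log\frac1u$ outside $E$, and $S_1\geq c(1-u)^2\geq c\,h_1$ on $E$. Consequently,
\begin{equation}\label{wells}
|g(u)-\chi|+|u-\chi|^2\leq CS_1.
\end{equation}

\subsection{Growth of the invaded volume}

\begin{proposition}\label{prop:vol}
Define $\uR(t)$ by $|B_{\uR(t)}|=H(t)$. If $\alpha\leq1$, then $\liminf_{t\to\infty}\uR(t)/R(t)\geq1$. If $\alpha>1$, then $\liminf_{t\to\infty}\uR(t)/t\geq c$.
\end{proposition}

\begin{proof}
For $\lambda>0$, let $J_\lambda=\min(J,\lambda)$, and let $q_\lambda,K_\lambda,\E_\lambda$ be the associated objects. The kernel $J_\lambda$ is integrable, $\|J_\lambda\|_{L^1}\to0$ as $\lambda\to0$, and $q_\lambda=q$ near infinity. The field $K_\lambda\ast\one_{B_r}$ is continuous and has bounded divergence. By \eqref{divV}, the divergence theorem and polar coordinates centered at a point of $\partial B_r$,
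\begin{equation}\label{ball}
P_\lambda(r):=\E_\lambda(\one_{B_r})=\int_{\partial B_r}\frac x{|x|}\cdot K_\lambda\ast\one_{B_r}=|\Sp|r^{d-1}\int_{\Sp_+}\omega_1\int_0^{2r\omega_1}q_\lambda(\sigma)\diff\sigma\diff\omega.
\end{equation}
In particular $P_\lambda$ is positive and increasing on $(0,\infty)$.

Fix $t$ and define $r$ by $|B_r|=|E|$. Lemma \ref{lem:riesz} gives $P_\lambda(r)\leq\E_\lambda(\chi)$. Moreover $\E_\lambda(u)\leq\D$ and, by \eqref{wells},
\[
\E_\lambda(u-\chi)\leq2\|J_\lambda\|_{L^1}\|u-\chi\|^2_{L^2}\leq C\|J_\lambda\|_{L^1}\D.
\]
The triangle inequality for $\E_\lambda^{1/2}$, and \eqref{wells} again, yield
\begin{equation}\label{iso}
P_\lambda(r)\leq\big(1+C\|J_\lambda\|_{L^1}^{1/2}\big)^2\D,\qquad\big|H-|B_r|\big|\leq C\D.
\end{equation}
Since $H\geq H(0)>0$, either $C\D\geq H(0)/2$ or $|B_r|\geq H(0)/2$. In both cases $\D$ is bounded from below by a positive number independent of $t$. Therefore $\uR(t)\to\infty$.

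Let $\alpha\leq1$ and $P(r)=\kappa|\Sp|r^{d-1}v(r)$. By \eqref{ball} and Lemma \ref{lem:asym}, $P_\lambda\sim P$ at infinity for every $\lambda$. Along times $t\to\infty$ at which $\D\leq P(\uR)$, the second inequality in \eqref{iso} gives $r/\uR\to1$, because $P(\uR)=o(\uR^d)$. We use the first inequality at these times, and we let $t\to\infty$ and then $\lambda\to0$. This shows that
\[
\liminf_{t\to\infty}\frac{\D(t)}{P(\uR(t))}\geq1.
\]
The function $H$ is nondecreasing and $|\Sp|\uR^{d-1}\uR'=H'\geq\D$ a.e. Hence $\uR'\geq(\kappa-o(1))v(\uR)$ a.e., and Lemma \ref{lem:asym} applies.

If $\alpha>1$, then $P_1(r)\geq cr^{d-1}$ for $r\geq1$. The same argument, with $\lambda=1$ and $P(r)=r^{d-1}$, gives $\uR'\geq c$ for a.e. large $t$.
\end{proof}

\subsection{A pointwise lower bound on $u$}

For a ball $U$ and $k\in[\frac12,1]$, the local dissipation is
\[
\D_k(U)=\iint_{U\times U}J(x-y)|w_k(x)-w_k(y)|^2\diff x\diff y+\int_U\big(\nu|\nabla w_k|^2+S_k\big)\diff x.
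\]
The next lemma replaces the Sobolev inequality in the iteration. The double integral alone would give the factor $r^\alpha$. The growth term improves it to $\tau(r)$, which matters for $\alpha\geq1$.

\begin{lemma}\label{lem:poinc}
Let $U$ be a ball and $k\in[\frac12,1]$.

(i) For $r\geq1$,
\[
r^{-d}\iint_{U\times U,\ |x-y|<r}|\chi(x)-\chi(y)|\diff x\diff y\leq C\tau(r)\D_k(U).
\]

(ii) Let $0<\sigma\leq\frac14$, and let $r>0$ be at most the radius of $U$. If $|U\cap\{w_k>\sigma\}|\leq2^{-d-1}|B_r|$, then
\[
|U\cap\{w_k>2\sigma\}|\leq C\sigma^{-2}\tau(r)\D_k(U).
\]
\end{lemma}

\begin{proof}
(i) Let $F(z)=\int_{U\cap(U-z)}|\chi(x+z)-\chi(x)|\diff x$. The left-hand side is $I=r^{-d}\int_{B_r}F$. Since $U$ is convex, $F(z)\leq2^jF(2^{-j}z)$. With $r_j=2^{-j}r$, this gives $I\leq r\,r_j^{-1-d}\int_{B_{r_j}}F$. We multiply by $r_j^{1-\alpha}$ and sum over the $j\geq0$ such that $r_j\geq1$. As $\sum r_j^{1-\alpha}\geq cv(r)$, we find
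\[
v(r)I\leq Cr\int(1+|z|)^{-d-\alpha}F(z)\diff z.
\]
Suppose that $u(x)<\frac14\leq u(y)$. If $u(x)\geq\frac18$, then $S_k(x)\geq c$. Otherwise $w_k(x)-w_k(y)\geq\frac18$. Thus, for all $x,y$,
\[
|\chi(x)-\chi(y)|\leq C\big(|w_k(x)-w_k(y)|^2+S_k(x)+S_k(y)\big).
\]
The claim follows, because $(1+|z|)^{-d-\alpha}$ is integrable and bounded by $CJ(z)$.

(ii) For $x\in U$, the set $U\cap B_r(x)$ contains a ball of radius $r/2$. So the points $y\in U\cap B_r(x)$ with $w_k(y)\leq\sigma$ fill a set of measure at least $cr^d$, and they all belong to $E$.

If $r\geq1$, we deduce from (i) that $|U\setminus E|\leq C\tau(r)\D_k(U)$. On $E\cap\{w_k>2\sigma\}$ we have $S_k\geq c\sigma^2$. Together with $\tau(r)\geq c$, this gives the result.

If $r<1$, we write
\[
\sigma^2|U\cap\{w_k>2\sigma\}|\leq Cr^{-d}\iint_{U\times U,\ |x-y|<r}|w_k(x)-w_k(y)|^2\diff x\diff y.
\]
In case (A) the right-hand side is at most $Cr^\alpha\D_k(U)$, since $J\geq cr^{-d-\alpha}$ on $B_r$. In case (B) it is at most $Cr^2\int_U|\nabla w_k|^2$, by convexity of $U$. We conclude with \eqref{tau}.
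\end{proof}

\begin{proposition}[De Giorgi iterations]\label{prop:DG}
For $M\geq1$ and $\delta\in(0,\frac14]$, there exists $\eps_0=\eps_0(M,\delta,d,J,\nu,G)>0$ with the following property. Let $\rho\geq1$, $T=\tau(\rho)/(4M)$, $t_*\geq T$ and $x_*\in\R^d$. Assume that $|\bar V|\leq Mv(\rho)$ on $\mathcal Q=B_\rho(x_*)\times(t_*-T,t_*)$, and that
\[
|\mathcal Q\cap\{u<1-\delta\}|\leq\eps_0\,\rho^dT.
\]
Then $u(t_*)\geq1-2\delta$ a.e. in $B_{\rho/2}(x_*)$.
\end{proposition}

\begin{proof}
We take $x_*=0$. We use balls which shrink faster than the drift:
\begin{gather*}
k_n=1-2\delta+2^{-n}\delta,\qquad t_n=t_*-\frac T2(1+2^{-n}),\\
\rho_n(t)=\frac\rho2+2^{-n-2}\rho+Mv(\rho)(t_*-t).
\end{gather*}
Note that $\rho/2\leq\rho_n(t)\leq\rho$ on $[t_*-T,t_*]$. The sequence
\[
y_n=\frac1{\rho^dT}\int_{t_n}^{t_*}|B_{\rho_n(t)}\cap\{u(t)<k_n\}|\diff t
\]
is nonincreasing, and $y_0\leq\eps_0$. We may assume that $y_n>0$ for all $n$.

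Let $U(t)=B_{\rho_{n+1}(t)}$ and $\zeta=\vartheta(t)\,\psi(|x|-Mv(\rho)(t_*-t))$. Here $\vartheta(t_n)=0$ and $\vartheta=1$ on $[t_{n+1},t_*]$. The function $\psi$ is nonincreasing, and such that the second factor equals $1$ on $U(t)$ and $0$ outside $B_{\rho_n(t)}$. We can take $0\leq\vartheta'\leq C2^n/T$ and $\Lambda=C2^n/\rho$. The bound on $\bar V$ implies $(\partial_t+\bar V\cdot\nabla)\zeta^2\leq C2^nT^{-1}\one_{\zeta>0}$. By \eqref{tau}, $\Lambda^\alpha+\Lambda^2\leq C4^n\rho^{-\alpha}\leq C4^n/T$. Hence \eqref{local} gives
\begin{equation}\label{cacc}
\sup_{t_{n+1}\leq t\leq t_*}\int_{U(t)}w_{k_n}^2\diff x+\int_{t_{n+1}}^{t_*}\D_{k_n}(U(t))\diff t\leq C_34^n\rho^dy_n.
\end{equation}
Set $\sigma=2^{-n-2}\delta$, so that $\{w_{k_n}>2\sigma\}=\{u<k_{n+1}\}$, and define $r$ by
\[
2^{-d-1}|B_r|=C_3\sigma^{-2}4^n\rho^dy_n.
\]
If $r\leq\rho/2$, the first term in \eqref{cacc} shows that Lemma \ref{lem:poinc}(ii) applies for $t\in[t_{n+1},t_*]$. We integrate it in time, and we use the second term in \eqref{cacc} and \eqref{tau}:
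\[
y_{n+1}\leq C\sigma^{-2}4^n\frac{\tau(r)}T\,y_n\leq CM\sigma^{-2}4^n\Big(\frac r\rho\Big)^{\alpha/2}y_n.
\]
If $r>\rho/2$, the final bound holds as well, since $y_{n+1}\leq y_n$. As $(r/\rho)^d=C\delta^{-2}16^ny_n$, we arrive at
\[
y_{n+1}\leq CM\delta^{-4}\,256^n\,y_n^{1+\frac\alpha{2d}}.
\]
By Lemma \ref{lem:geom}, $y_n\to0$ if $\eps_0$ is small enough. Therefore $u\geq1-2\delta$ a.e. in $B_{\rho/2}\times(t_*-T/2,t_*)$. The weak continuity extends this bound to $t=t_*$.
\end{proof}

\subsection{The limit $t\to\infty$}

Let $\alpha\leq1$. The statements of Theorem \ref{thm:acc} on $\{|x|\geq(1+\eta)R(t)\}$ follow from Proposition \ref{prop:outer}. For the inner region, we combine $\oR\sim R$ with Proposition \ref{prop:vol} and \eqref{gtail}:
\begin{equation}\label{defect}
\frac12\int_{B_{\oR(t)}}(1-u)^2\leq\int_{B_{\oR(t)}}\big(1-g(u)\big)\leq|B_{\oR(t)}|-H(t)+C\oR(t)^{d-1}=o\big(R(t)^d\big).
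\end{equation}
Fix $\eta\in(0,1)$ and $\delta\in(0,\frac14]$. For $t_*$ large, let $\rho=\eta R(t_*)/2$ and $|x_*|\leq(1-\eta)R(t_*)$. By \eqref{outer}, there is $M\geq1$, depending on $\eta$ but not on $t_*$, such that $\|\bar V\|_{L^\infty}+\oR'\leq Mv(\rho)$ on $[0,t_*]$. Since $\tau(\rho)\leq Ct_*$, we can also arrange that $T=\tau(\rho)/(4M)\leq t_*/2$. For $t\in[t_*-T,t_*]$,
\[
\oR(t)\geq\oR(t_*)-\frac\rho4\geq\Big(1-\frac\eta2\Big)R(t_*),
\]
so that $B_\rho(x_*)\subset B_{\oR(t)}$. By \eqref{defect}, $|\mathcal Q\cap\{u<1-\delta\}|=o(\rho^dT)$ as $t_*\to\infty$, uniformly in $x_*$. For $t_*$ large, Proposition \ref{prop:DG} gives $u(t_*)\geq1-2\delta$ a.e. in $B_{(1-\eta)R(t_*)}$. Since $\delta$ is arbitrary, Theorem \ref{thm:acc} is proved. \qed

\section{Linear invasion: proof of Theorem \ref{thm:lin}}

Let $\alpha>1$, so that $v=1$, $\tau(r)=r$ and $\bar K\in L^1(\R^d)$. By \eqref{outer}, there is $c_+\geq1$, depending only on $d,J,\nu,G$, such that $\oR(t)\leq c_+t/2$ for large $t$. The statements on $\{|x|\geq c_+t\}$ then follow from Proposition \ref{prop:outer}.

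The radii $\uR$ and $\oR$ are now only comparable, and we have to locate the invaded set. We do this with a local version of the isoperimetric argument. We set $M=\max(1,\|\bar K\|_{L^1})$, so that $|\bar V|\leq M$.

\medskip
\noindent\textbf{Step 1. The local entropy is almost monotone.} Let $0\leq\zeta_0\leq1$ be smooth, equal to $1$ on $B_{1/2}$, positive in $B_1$ and zero outside. For $\rho\geq1$, set
\[
\zeta(x)=\zeta_0(x/\rho),\qquad\Phi(t)=\int h_1\zeta^2\diff x,\qquad f=\zeta w_1=\zeta(1-u).
\]
We claim that, for $\eta\in(0,\frac12]$, there is $c_\eta>0$ such that
\begin{equation}\label{almost}
\ddt\Phi+c_\eta\D_1(B_{(1-\eta)\rho})\leq C\rho^{d-\alpha}.
\end{equation}
Write $\delta_zf=f-f(\cdot-z)$. We average the inequality $\|\delta_zf\|_{L^2}^2\leq2\|\delta_yf\|_{L^2}^2+2\|\delta_{z-y}f\|_{L^2}^2$ over $|y|<1+|z|$. With \eqref{Jbounds}, this gives $\|\delta_zf\|^2_{L^2}\leq C(1+|z|)^\alpha\E(f)$. Since $\bar K$ is odd and integrable,
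\[
\zeta|\bar V|\leq\int_{|z|<\rho}|\bar K(z)|\Big(|\delta_zf|+\frac{C|z|}\rho\Big)\diff z+\int_{|z|\geq\rho}|\bar K|\leq\int_{|z|<\rho}|\bar K(z)||\delta_zf|\diff z+C\rho^{1-\alpha}.
\]
We have $\int_{|z|<\rho}|\bar K|(1+|z|)^{\alpha/2}\leq C\rho^{1-\alpha/2}$, and therefore
\[
\int h_1\bar V\cdot\nabla\zeta^2\leq\frac C\rho\int_{B_\rho}\zeta|\bar V|\leq C\rho^{\frac{d-\alpha}2}\E(f)^{\frac12}+C\rho^{d-\alpha}\leq\frac14\E(f)+C\rho^{d-\alpha}.
\]
We insert this in \eqref{local} with $k=1$. To obtain \eqref{almost}, it remains to note that $\zeta$ is bounded from below on $B_{(1-\eta)\rho}$ in terms of $\eta$, that $\E(\zeta)\leq C\rho^{d-\alpha}$, and that
\[
\zeta(x)|w_1(x)-w_1(y)|\leq|f(x)-f(y)|+|\zeta(x)-\zeta(y)|.
\]
Over a time interval of length $O(\rho)$, the right-hand side of \eqref{almost} contributes only $o(\rho^d)$, because $\alpha>1$.

\medskip
\noindent\textbf{Step 2. Invasion in measure.} We show that for every $\eps>0$ there is $N\geq1$, independent of $u$, such that for all large $\rho$,
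\begin{equation}\label{measure}
\Phi(t)\leq\eps\rho^d\qquad\text{for }2N\rho\leq t\leq3N\rho.
\end{equation}
At the time $\rho/c_+\leq\rho$ we have $\oR\leq\rho/2$. By Proposition \ref{prop:vol} and \eqref{gtail}, $\int g(u)\zeta^2\geq4\theta\rho^d$ at that time, for $\rho$ large, with $\theta>0$ independent of $u$. Since $\int g(u)\zeta^2=\int\zeta^2-\Phi$, inequality \eqref{almost} implies that, for fixed $N$ and large $\rho$,
\[
\int_{B_\rho}g(u(t))\diff x\geq2\theta\rho^d\qquad\text{for }\rho\leq t\leq3N\rho.
\]
Let $U=B_{(1-\eta)\rho}$. Integrating \eqref{almost} and using $0\leq\Phi\leq C\rho^d$, we find $t_1\in[N\rho,2N\rho]$ at which $\D_1(U)\leq C\rho^{d-1}/(c_\eta N)$. At this time, \eqref{wells} gives
\[
|U\cap E|\geq2\theta\rho^d-C\eta\rho^d-C\D_1(U)\geq\theta\rho^d,
\]
provided that $\eta$ is small and $\rho$ is large. Lemma \ref{lem:poinc}(i) with $r=2\rho$ reads
\[
|U\cap E|\,|U\setminus E|\leq C\rho^{d+1}\D_1(U).
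\]
Using \eqref{wells} once more, we obtain
\[
\Phi(t_1)\leq|U\setminus E|+C\D_1(U)+C\eta\rho^d\leq\Big(\frac C{\theta c_\eta N}+C\eta+o(1)\Big)\rho^d.
\]
We choose first $\eta$ small and then $N$ large. By \eqref{almost}, the bound propagates up to the time $3N\rho$ with an error $o(\rho^d)$. This proves \eqref{measure}.

\medskip
\noindent\textbf{Step 3. Uniform convergence.} On $\{u<\frac34\}$ we have $h_1\geq\frac1{32}$. Hence, for $\eps$ small in terms of $\eps_0(M,\frac14)$, estimate \eqref{measure} allows us to apply Proposition \ref{prop:DG} in $B_{\rho/2}$, with $\delta=\frac14$ and $t_*=3N\rho$. With $c_1=1/(12N)$, we conclude that
\[
u(t)\geq\frac12\quad\text{a.e. in }B_{c_1t},\qquad\text{for all large }t.
\]
Now let $t_*$ be large and $\rho=c_1t_*$. On $B_{\rho/2}\times(t_*/2,t_*)$ we have $u\geq\frac12$, so that $(1-u)^2\leq CS_1$ there. By \eqref{almost} with $\eta=\frac12$,
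\[
\int_{t_*/2}^{t_*}\int_{B_{\rho/2}}(1-u)^2\diff x\diff t\leq C\rho^d+Ct_*\rho^{d-\alpha}=o(\rho^{d+1}).
\]
For any $\delta\in(0,\frac14]$, Proposition \ref{prop:DG} thus applies in $B_{\rho/2}$ when $t_*$ is large, with $T=\rho/(8M)\leq t_*/2$. It gives $u(t_*)\geq1-2\delta$ a.e. in $B_{\rho/4}$. Theorem \ref{thm:lin} follows, with $c_-=c_1/4$. \qed

\appendix

\section{Technical tools}\label{app}

We begin with three classical results. The first one is \cite[Ch.~II, Lemma 5.6]{LSU}.

\begin{lemma}\label{lem:geom}
Let $y_n\geq0$ satisfy $y_{n+1}\leq AL^ny_n^{1+\theta}$, with $A,\theta>0$ and $L>1$. If $y_0\leq A^{-1/\theta}L^{-1/\theta^2}$, then $y_n\to0$.
\end{lemma}

The second one is the local boundedness of solutions to parabolic equations \cite[Ch.~VI]{Lieberman}.

\begin{lemma}\label{lem:moser}
Let $\nu>0$, and let $f\in L^\infty_tL^2_x\cap L^2_tH^1_x$ solve $\partial_tf+\DIV(fW)=\nu\Delta f+af$ in $B_1\times(-1,0)$, with $|W|+|a|\leq M$. Then
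\[
\|f\|_{L^\infty(B_{1/2}\times(-1/4,0))}\leq C(d,\nu,M)\|f\|_{L^2(B_1\times(-1,0))}.
\]
\end{lemma}

The third one is the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, applied to the identity $\E(\one_E)=\|J\|_{L^1}|E|-\iint_{E\times E}J(x-y)\diff x\diff y$.

\begin{lemma}\label{lem:riesz}
If $J\geq0$ is integrable, radial and nonincreasing, and if $|E|=|B_r|$, then $\E(\one_E)\geq\E(\one_{B_r})$.
\end{lemma}

The next lemma explains the definition \eqref{defR}.

\begin{lemma}\label{lem:asym}
Let $\alpha\leq1$.

(i) If $\widetilde q\geq0$ is bounded, $\widetilde q\sim q$ at infinity and $0\leq\gamma(r)=o(r)$, then
\[
\int_{\Sp_+}\omega_1\int_0^{2r\omega_1+\gamma(r)}\widetilde q(\sigma)\diff\sigma\diff\omega\sim\kappa v(r)\qquad\text{as }r\to\infty.
\]

(ii) Let $f$ be nondecreasing and tend to infinity. If $f'\geq(\kappa-o(1))v(f)$ a.e., then $\liminf f/R\geq1$. If $f$ is $C^1$ and $f'\sim\kappa v(f)$, then $f\sim R$.
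\end{lemma}

\begin{proof}
(i) By \eqref{Jbounds}, the inner integral divided by $v(r)$ is bounded. It converges to $J_\infty(2\omega_1)^{1-\alpha}/(\alpha(1-\alpha))$ if $\alpha<1$, and to $J_\infty$ if $\alpha=1$. We conclude by dominated convergence.

(ii) Let $\Theta(r)=\int_0^r\diff\sigma/v(\sigma)$. The increments of a nondecreasing function dominate the integral of its derivative. So $\Theta(f(t))\geq(\kappa-o(1))t$ in the first case, while $\Theta(f(t))\sim\kappa t$ in the second. Finally, $\Theta^{-1}(y)=(\alpha y)^{1/\alpha}$ if $\alpha<1$, and $\Theta^{-1}(y)\sim y\log y$ if $\alpha=1$.
\end{proof}

We end with the construction of weak solutions.

\begin{proof}[Proof of Lemma \ref{exist}]
\textit{Case (B).} Extend $G$ continuously by constants outside $[0,1]$. We have $\|K\ast u\|_{L^\infty}\leq C\|u\|_{L^1\cap L^\infty}$, and the gradient of the heat kernel has $L^1$ norm $Ct^{-1/2}$. The Duhamel formula and the contraction principle give a local solution in $L^\infty(0,T;L^1\cap L^\infty)$. Since $uV$ and $uG(u)$ are bounded in $L^2$, this solution belongs to $C([0,T];L^2)\cap L^2(0,T;H^1)$.

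As $\DIV V$ is bounded, testing with $\min(u,0)$ and using the Gronwall lemma gives $u\geq0$. When we test with $(u-1)^+$, the source vanishes and the transport term equals $\frac12\E(u,(u^2-1)^+)\geq0$. Hence $u\leq1$. The mass grows at most exponentially, so the solution is global.

\textit{Case (A).} Let $u_n$ be the solution of case (B) with $J_n=\min(J,n)$ and $\nu=1/n$. We have $|K_n|\leq|K|$ and $K_n\to K$ pointwise. For $u_n$, identity \eqref{mom} also holds with $\ell=1$, and then the constants in the proof of Lemma \ref{lem:mom} do not depend on $n$. Thus $\int u_ne^{\langle x\rangle}$ and $\int g(u_n)$ are bounded on $[0,T]$, uniformly in $n$. The inequality $\ddt H\geq\D$ yields $\int_0^T\E_n(u_n)\diff t\leq C(T,u_0)$.

By \eqref{mom}, the functions $t\mapsto\int u_n\phi$ are equi-Lipschitz on $[0,T]$ for each test function $\phi$. Along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $L^2$ for all $t$, with $u$ weakly continuous and $0\leq u\leq1$. For fixed $\eps$, the moment bound then implies $\varphi_\eps\ast u_n\to\varphi_\eps\ast u$ in $L^2(\R^d\times(0,T))$. Moreover, for $n$ large in terms of $\eps$,
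\[
\int_0^T\|u_n-\varphi_\eps\ast u_n\|_{L^2}^2\diff t\leq C\eps^\alpha\int_0^T\E_n(u_n)\diff t.
\]
Hence $u_n\to u$ in $L^2$, and by the moment bound in $L^1$, on $\R^d\times(0,T)$. The Fatou lemma gives $\int_0^T\E(u)\diff t<\infty$. We can pass to the limit in \eqref{mom} for compactly supported $\phi$. Undoing the symmetrization in $N(\phi)$ shows that $u$ solves \eqref{eq}.
\end{proof}

\end{document}
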